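\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\theoremstyle{definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\g}{\mathfrak g}
\newcommand{\C}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}

\title{Braided tensor categories of Lie type and their uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\g$ be any simple complex Lie algebra. We prove that a semisimple braided tensor category with the fusion rules of $\g$ is the module category of $\g$ or of a quantum group $U_q(\g)$, up to a twist by a quadratic form. We prove the corresponding result for ribbon categories with the fusion rules of the affine algebra $\hat\g$ at any sufficiently large level. As an application we obtain the existence and uniqueness of vertex operator algebra extensions built from modules with these fusion rules.
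\end{abstract}

\section{Introduction}

The subject of this paper is the question whether the braided tensor categories attached to a simple Lie algebra $\g$ can be recovered from their fusion rules.

The first answers were given by Fr\"ohlich and Kerler \cite{FK} for $\mathfrak{sl}_2$ and by Kazhdan and Wenzl \cite{KW} for $\mathfrak{sl}_n$. It was proved in \cite{KW}, without assuming a braiding, that a rigid semisimple category with the fusion rules of $\mathfrak{sl}_n$, or with their truncation at level $k$, is a twist of a quantum group category. Tuba and Wenzl \cite{TW} classified the ribbon categories with the fusion rules of the orthogonal and symplectic groups, and $SO(N)$ was studied in \cite{Co}. Type $G_2$ was treated in \cite{MPS,MW}. In a different direction, Kazhdan and Lusztig \cite{KL} identified one particular category, defined by the Knizhnik--Zamolodchikov equations, with a quantum group category; see also \cite{NT1}.

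These classifications rest on generators and relations for centralizer algebras, such as the Hecke and Birman--Murakami--Wenzl algebras. As far as we know, the problem has remained open for $F_4$, $E_6$, $E_7$, $E_8$ and for general spin groups. Our first goal is to solve it for braided categories, by one argument for all $\g$. The answer is that such a category is determined by a single quadratic form on the weight lattice and is a twist of a quantum group category (Theorem \ref{main1}). The second goal is the same classification for ribbon categories with the level $k$ fusion rules, for all $k\ge k_0(\g)$ (Theorem \ref{main2}). Last, we show that two families of modules with these fusion rules can be glued to a vertex operator algebra exactly when the conformal weights add up to integers, and then in only one way (Theorem \ref{main3}). The bound $k_0(\g)$ is not effective. We do not treat small levels or categories without a braiding.

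A related uniqueness argument appears in the work of Dong, Jiao and Yu \cite{DJY} on the $6A$-algebra, continued in \cite{DZ,GZ}. They describe a product by scalars on one-dimensional spaces of intertwining operators, and determine the scalars from commutativity and a few known $2\times2$ braiding matrices. They also turn inequalities between multiplicities into equalities by comparing dimensions. In our setting the braiding matrices are unknown, but the one-dimensional spaces $\Hom(X_\lambda\ot X_\mu,X_{\lambda+\mu})$ always carry a product which is commutative up to scalars. This product and a dimension count force the braiding to be triangular, and its $2\times 2$ blocks then determine the category.

Several ideas are borrowed. Building a fiber functor as a limit over highest weights goes back to \cite{KL}. Reading off generators from a triangular $R$-matrix goes back to \cite{FRT}. Ultraproducts of tensor categories are used in \cite{De}, and the path bases of Section 4 are a standard tool of subfactor theory.

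Section 2 collects the facts we need and introduces the quadratic form. Section 3 treats the fusion rules of $\g$, and Section 4 the fusion rules at level $k$. Section 5 contains the application to vertex operator algebras.

\section{Preliminary}

Our references for tensor categories and ribbon graphs are \cite{EGNO,BK}. Monoidal categories are taken to be strict.

\subsection{Basics}

Let $\alpha_i$ and $\omega_i$, $1\le i\le r$, be the simple roots and fundamental weights of $\g$, and $\rho=\sum\omega_i$. We denote the weight lattice by $P$, the dominant weights by $P^+$ and the root lattice by $\Lambda$. We write $\lambda=\sum\lambda_i\omega_i$, and $\mu\le\lambda$ if $\lambda-\mu$ is a sum of simple roots. The invariant form is normalized by $(\alpha,\alpha)=2$ for short roots. Put $d_i=(\alpha_i,\alpha_i)/2$ and $d=\max d_i$.

Let $V_\lambda$ be the simple module of highest weight $\lambda$, with weight spaces $V_\lambda(\mu)$. The tensor product multiplicities satisfy
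\begin{equation}\label{bound}
N_{\lambda,\nu}^{\nu+\mu}\le\dim V_\lambda(\mu),\qquad N_{\lambda,\nu}^{\lambda+\nu}=1 .
\end{equation}

Let $\vartheta$ be the highest root and $h^\vee$ the dual Coxeter number. The \emph{level} of $\lambda$ is $\langle\lambda,\vartheta^\vee\rangle$, and $P_k$ is the set of dominant weights of level at most $k$. The level $k$ fusion ring is a quotient of the representation ring of $\g$. The images of the $V_\lambda$, $\lambda\in P_k$, form its basis, and the $V_\lambda$ of level $k+1$ map to zero. Its structure constants are at most $N_{\lambda,\mu}^\nu$, with equality if $\lambda+\mu\in P_k$. We always assume that $P_k$ contains all $\omega_i+\omega_j$.

\begin{definition}
A \emph{category of type $\g$} is a semisimple $\C$-linear braided monoidal category whose simple objects are $X_\lambda$, $\lambda\in P^+$, with $\End X_\lambda=\C$, $X_0=\mathbf 1$ and $X_\lambda\ot X_\mu\cong\bigoplus_\nu N_{\lambda,\mu}^\nu X_\nu$. All objects are finite sums of simple ones. A \emph{category of type $\hat\g_k$} is defined in the same way with $P_k$ and the level $k$ fusion rules. An \emph{equivalence} of such categories is a linear braided monoidal equivalence which preserves the labels $\lambda$.
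\end{definition}

A quadratic form $\epsilon:P/\Lambda\to\C^\times$ defines a pointed braided category with simple objects $\delta_x$, $x\in P/\Lambda$, in which the self-braiding of $\delta_x$ is $\epsilon(x)$ \cite[\S8.4]{EGNO}. The \emph{twist} $\cC^\epsilon$ is the subcategory of its Deligne product with $\cC$ spanned by the $X_\lambda\boxtimes\delta_{\lambda+\Lambda}$. It has the same type as $\cC$, and twisting by $\epsilon^{-1}$ undoes the operation. A \emph{Galois conjugate} of $\cC$ is obtained by applying a field automorphism of $\C$.

\subsection{Quantum groups}

Fix a positive integer $n_0$ with $n_0(P,P)\subset\mathbb Z$. For $\zeta\in\C^\times$ put $q=\zeta^{n_0}$, $q_i=q^{d_i}$ and $q^{(\lambda,\mu)}=\zeta^{n_0(\lambda,\mu)}$. On a $P$-graded space, $K_\beta$ acts in degree $\mu$ by $q^{(\beta,\mu)}$, and $K_i=K_{\alpha_i}$.

Let $\cR_1$ be the category of finite-dimensional $\g$-modules. If $\zeta$ is not a root of unity, let $\cR_\zeta$ be the category of finite-dimensional $P$-graded $U_q(\g)$-modules. The generators $E_i,F_i$ have degrees $\alpha_i,-\alpha_i$. They satisfy the quantum Serre relations and
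\begin{gather}
[E_i,F_j]=\delta_{ij}\frac{K_i-K_i^{-1}}{q_i-q_i^{-1}},\label{EF}\\
\Delta(E_i)=E_i\ot K_i^{-1}+1\ot E_i,\qquad \Delta(F_i)=F_i\ot1+K_i\ot F_i .\label{cop}
\end{gather}
On a finite-dimensional $P$-graded space $M$ the Serre relations follow from (\ref{EF}). Indeed, for $j\neq i$ the operators $F_j$ and $E_jK_j$ are highest and lowest weight vectors for the adjoint action of the $i$-th copy of $U_{q_i}(\mathfrak{sl}_2)$ on the finite-dimensional space $\End M$.

For the first two parts of the next proposition see \cite{J,BK}. The third is the main theorem of \cite{NT2}.

\begin{proposition}\label{qg}
Suppose that $\zeta$ is not a root of unity.

(i) $\cR_\zeta$ is a ribbon category of type $\g$. Its simple objects have the same characters as the $V_\lambda$, and their categorical dimensions are
\begin{equation}\label{qdim}
\prod_{\alpha>0}\frac{q^{(\lambda+\rho,\alpha)}-q^{-(\lambda+\rho,\alpha)}}{q^{(\rho,\alpha)}-q^{-(\rho,\alpha)}} .
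\end{equation}

(ii) If $x$ is a lowest weight vector of weight $\mu$ and $y$ a highest weight vector of weight $\mu'$ in two simple modules, then $x\ot y$ generates their tensor product, and the braiding sends it to $q^{(\mu,\mu')}y\ot x$.

(iii) Every equivalence $\cR_\zeta\to\cR_\zeta$ is monoidally isomorphic to the identity.
\end{proposition}

For $\zeta=\exp\bigl(\pi i/(n_0d(k+h^\vee))\bigr)$, let $\cD_k$ be the category of tilting modules of Lusztig's quantum group modulo negligible morphisms. It is a modular category of type $\hat\g_k$ \cite{AP,BK,Sa}. For $\lambda\in P_k$ the Weyl module of highest weight $\lambda$ is simple and tilting, and its image is $X_\lambda$.

\subsection{Cartan products}

Let $\cC$ be of type $\g$ or $\hat\g_k$, with braiding $c$. In the second case all sums of weights below are required to lie in $P_k$. The object $T_\lambda=X_{\omega_1}^{\ot\lambda_1}\ot\cdots\ot X_{\omega_r}^{\ot\lambda_r}$ contains $X_\lambda$ exactly once, and we identify $X_\lambda$ with this summand. The summand $X_{\lambda+\mu}$ of $X_\lambda\ot X_\mu$ is called the \emph{Cartan component}.

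Let $T_\lambda\ot T_\mu\to T_{\lambda+\mu}$ be the positive permutation braid which sorts the factors and keeps equal factors in order. It induces a nonzero morphism
\[
m_{\lambda,\mu}:X_\lambda\ot X_\mu\to X_{\lambda+\mu}.
\]
These morphisms are associative. Indeed, in both ways of sorting $T_\lambda\ot T_\mu\ot T_\nu$ any two strands cross at most once, so the two braids are equal. Let $\iota_{\lambda,\mu}$ be the unique section of $m_{\lambda,\mu}$. The sections are coassociative.

By (\ref{bound}) there are nonzero scalars $\chi(\lambda,\mu)$ such that
\begin{equation}\label{chi}
m_{\mu,\lambda}\,c_{X_\lambda,X_\mu}=\chi(\lambda,\mu)\,m_{\lambda,\mu},\qquad
c_{X_\lambda,X_\mu}\,\iota_{\lambda,\mu}=\chi(\lambda,\mu)\,\iota_{\mu,\lambda}.
\end{equation}
Associativity and the hexagon axioms show that $\chi$ extends to a bicharacter of $P$. Put
\[
Q(\lambda)=Q_\cC(\lambda)=\chi(\lambda,\lambda),\qquad b(\lambda,\mu)=\chi(\lambda,\mu)\chi(\mu,\lambda).
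\]
These are the eigenvalues of the self-braiding and of the double braiding on Cartan components, so they are invariant under equivalence. We have $Q_{\cC^\epsilon}=\epsilon Q_\cC$. For $\cR_\zeta$ and $\cD_k$ we have $Q(\lambda)=q^{(\lambda,\lambda)}$.

Multiplying $m_{\lambda,\mu}$ by a bicharacter $\sigma(\lambda,\mu)$ preserves associativity and multiplies $\chi(\lambda,\mu)$ by $\sigma(\mu,\lambda)/\sigma(\lambda,\mu)$. In this way $\chi$ can be replaced by any bicharacter with the same $Q$. We use this freedom only in Section 3.3.

\section{Structure of categories of type $\g$}

In this section $\cC$ is a category of type $\g$. We do not assume that it is rigid.

\subsection{Weight spaces}

A \emph{module} $M$ is a family of objects $M_\nu$, $\nu\in P^+$, with an associative unital action $a:M_\nu\ot X_\eta\to M_{\nu+\eta}$. Modules form an abelian category. The $X_\nu$ with the Cartan products form a module $A$. If $Y\in\cC$ and $M$ is a module, so is $Y\ot M$.

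For $f\in\Hom(X_\lambda,M_\nu)$ and $\xi\in P^+$ put
\[
f*\xi=a(f\ot1)\iota_{\lambda,\xi}\in\Hom(X_{\lambda+\xi},M_{\nu+\xi}).
\]
Then $(f*\xi)*\xi'=f*(\xi+\xi')$. So we can define $P$-graded vector spaces $\Phi(M)$ and $\Omega(Y)$ by
\[
\Phi(M)_\mu=\varinjlim_\nu\Hom(X_{\nu+\mu},M_\nu),\qquad \Omega(Y)=\Phi(Y\ot A).
\]
Here $X_\lambda=0$ if $\lambda$ is not dominant. The functor $\Phi$ is exact, $\Omega(\mathbf1)=\C$, and (\ref{bound}) gives
\begin{equation}\label{ineq}
\dim\Omega(X_\lambda)_\mu\le\dim V_\lambda(\mu).
\end{equation}
The identity $X_\lambda\to X_\lambda\ot X_0$ defines a vector $v_\lambda\in\Omega(X_\lambda)_\lambda$. It is nonzero because $1*\xi=\iota_{\lambda,\xi}$. Let $v_\lambda^*$ be the functional on $\Omega(X_\lambda)$ which is $1$ on $v_\lambda$ and vanishes in the other degrees.

For $g\in\Hom(X_\kappa,Y\ot X_\eta)$ and $f\in\Hom(X_\lambda,M_\nu)$ define
\begin{equation}\label{prod}
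g\cdot f=\chi(\eta,\lambda)^{-1}\,(1_Y\ot a\,c_{X_\eta,M_\nu})(g\ot f)\,\iota_{\kappa,\lambda}\ \in\Hom(X_{\kappa+\lambda},Y\ot M_{\nu+\eta}).
\end{equation}
We have
\[
(g*\xi)\cdot f=(g\cdot f)*\xi=g\cdot(f*\xi).
\]
On the left, naturality moves the new crossing to $X_\xi\ot X_\lambda$, where (\ref{chi}) replaces it by $\chi(\xi,\lambda)$. On the right, the new crossing is on $X_\eta\ot X_\xi$ and is replaced by $\chi(\eta,\xi)$. In both cases the scalar in (\ref{prod}) compensates. Hence (\ref{prod}) induces graded maps
\[
J_{Y,M}:\Omega(Y)\ot\Phi(M)\to\Phi(Y\ot M),
\]
natural in $Y$ and $M$.

These maps are unital and associative. For $h\in\Hom(X_\pi,Z\ot X_\xi)$, both $(h\cdot g)\cdot f$ and $h\cdot(g\cdot f)$ carry the scalar $\chi(\xi,\kappa+\lambda)^{-1}\chi(\eta,\lambda)^{-1}$. Both use the positive permutation braid from $X_\xi\ot Y\ot X_\eta\ot M_\nu$ to $Y\ot M_\nu\ot X_\eta\ot X_\xi$.

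Call $M$ \emph{bounded} if there is a finite set $S\subset P$ such that every $M_\nu$ is a sum of objects $X_{\nu+\mu}$ with $\mu\in S$. Call it \emph{pure} if $S$ can be taken to have one element. By (\ref{bound}), $X\ot A$ is bounded for all $X\in\cC$.

Let $M^{\le\mu}_\nu$ be the sum of the isotypic components of $M_\nu$ of types $X_{\nu+\mu'}$ with $\mu'\le\mu$, and define $M^{<\mu}_\nu$ likewise. These families are submodules, since every constituent of $X_{\nu+\mu'}\ot X_\eta$ has label at most $\nu+\eta+\mu'$.

\begin{lemma}\label{J}
If $M$ is bounded, then $J_{Y,M}$ is an isomorphism.
\end{lemma}

\begin{proof}
The source and target are exact in $M$. If $\mu$ is minimal in $S$, then $M^{\le\mu}$ is pure and the quotient is bounded with a smaller set $S$. So we may assume that $S=\{\mu\}$.

Then $M_\nu=W_\nu\ot X_{\nu+\mu}$ with $W_\nu=\Hom(X_{\nu+\mu},M_\nu)$. For $f\in W_\nu$ and $\lambda=\nu+\mu$ we have $a(f\ot1)=(f*\eta)m_{\lambda,\eta}$. Therefore
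\[
\Hom(X_{\nu+\mu'},Y\ot M_\nu)=W_\nu\ot\Hom(X_{\nu+\mu'},Y\ot X_{\nu+\mu})
\]
is a tensor product of directed systems, with limit $\Phi(M)_\mu\ot\Omega(Y)_{\mu'-\mu}$. By (\ref{chi}),
\begin{equation}\label{pure}
g\cdot f=\bigl(1_Y\ot(f*\eta)\bigr)(g*\lambda).
\end{equation}
Thus $J_{Y,M}$ just exchanges the two factors.
\end{proof}

\begin{proposition}\label{fiber}
$\Omega$ is a monoidal functor to $P$-graded vector spaces, and $\Omega(X_\lambda)$ has the character of $V_\lambda$. The class $[g]\in\Omega(Y)$ of $g\in\Hom(X_\kappa,Y\ot X_\eta)$ is
\begin{equation}\label{expect}
[g]=(1\ot v_\eta^*)\,\Omega(g)\,v_\kappa .
\end{equation}
\end{proposition}

\begin{proof}
The first statement is Lemma \ref{J} for the modules $X\ot A$. Since $\Omega$ is nonzero on every simple object, $(\dim\Omega(X_\lambda))^n$ is at least the length of $V_\lambda^{\ot n}$. By Weyl's formula the constituents of $V_\lambda^{\ot n}$ have dimension bounded by a polynomial in $n$. Taking $n$-th roots gives $\dim\Omega(X_\lambda)\ge\dim V_\lambda$. So all the inequalities (\ref{ineq}) are equalities.

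For (\ref{expect}), let $B$ be the pure module $B_\nu=X_{\eta+\nu}$. Then $\Phi(B)$ is spanned by the class $[1]$ of the identity $X_\eta\to B_0$. The Cartan products give a morphism $p:X_\eta\ot A\to B$ with $\Phi(p)=v_\eta^*$. The map $\Phi(1_Y\ot p)$ sends $\Omega(g)v_\kappa$ to the class of $g:X_\kappa\to Y\ot B_0$. By (\ref{pure}) this class is $J_{Y,B}([g]\ot[1])$. Now use the naturality of $J$.
\end{proof}

From now on we identify $\Omega(X\ot Y)$ with $\Omega(X)\ot\Omega(Y)$ and write $c$ for $\Omega(c)$. By (\ref{prod}), $\Omega(\iota_{\lambda,\mu})v_{\lambda+\mu}=v_\lambda\ot v_\mu$.

\subsection{Braiding matrices}

\begin{proposition}\label{tri}
For $x\in\Omega(X)_\mu$ and $y\in\Omega(Y)_{\mu'}$,
\[
c(x\ot y)\in\chi(\mu,\mu')\,y\ot x+\bigoplus_{\beta>0}\Omega(Y)_{\mu'+\beta}\ot\Omega(X)_{\mu-\beta}.
\]
\end{proposition}

\begin{proof}
Put $M=X\ot A$. Represent $x$ by $g:X_\kappa\to M_\eta$ and $y$ by $f:X_\lambda\to Y\ot X_\nu$, where $\kappa-\eta=\mu$ and $\lambda-\nu=\mu'$. By (\ref{prod}) and (\ref{chi}),
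\[
g\cdot f=\chi(\eta,\mu')^{-1}(1_{X\ot Y}\ot m_{\eta,\nu})(1_X\ot c_{X_\eta,Y}\ot1)(g\ot f)\iota_{\kappa,\lambda}.
\]
Compose with $c_{X,Y}\ot1$ and move $g$ through the braiding. We find that $c(x\ot y)$ is represented by
\[
h=\chi(\eta,\mu')^{-1}\bigl(1_Y\ot a(g\ot1)\bigr)(c_{X_\kappa,Y}\ot1)(1\ot f)\iota_{\kappa,\lambda}.
\]
As $g$ takes values in $M^{\le\mu}$, the class of $h$ lies in $\Phi(Y\ot M^{\le\mu})$. By Lemma \ref{J} this space is $\bigoplus_{\beta\ge0}\Omega(Y)\ot\Omega(X)_{\mu-\beta}$.

The term with $\beta=0$ can be computed in the pure module $M^{\le\mu}/M^{<\mu}$, where $a(g\ot1)=(g*\nu)m_{\kappa,\nu}$. Using (\ref{chi}) twice, we get
\[
(1_Y\ot m_{\kappa,\nu})(c_{X_\kappa,Y}\ot1)(1\ot f)\iota_{\kappa,\lambda}
=\chi(\kappa,\nu)^{-1}(1_Y\ot m_{\nu,\kappa})(f\ot1)c_{X_\kappa,X_\lambda}\iota_{\kappa,\lambda}
=\chi(\kappa,\mu')\,f*\kappa .
\]
By (\ref{pure}), $h$ becomes $\chi(\mu,\mu')\,f\cdot g$. Since $c$ preserves the total degree, the proposition follows.
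\end{proof}

Put $t_i=b(\alpha_i,\omega_i)$. Let $u=v_{\omega_i}$, and let $u'$ span $\Omega(X_{\omega_i})_{\omega_i-\alpha_i}$. With $s=Q(\omega_i)$, $x=\chi(\alpha_i,\omega_i)$ and $y=\chi(\omega_i,\alpha_i)$, Proposition \ref{tri} gives the braiding matrix
\begin{equation}\label{two}
c(u'\ot u)=sx^{-1}\,u\ot u',\qquad c(u\ot u')=sy^{-1}\,u'\ot u+z_i\,u\ot u'
\end{equation}
for some scalar $z_i$. Note that $xy=t_i$.

\begin{lemma}\label{matrices}
(i) We have
\begin{equation}\label{Winv}
b(\alpha_i,\omega_j)=1\quad(j\ne i),\qquad Q(\alpha_i)=b(\alpha_i,\omega_i).
\end{equation}

(ii) If $t_i\neq1$, then $z_i\ne0$ and $t_i$ is not a root of unity.
\end{lemma}

\begin{proof}
(i) For $j\ne i$ the vector $u'\ot v_{\omega_j}$ spans its weight space, and its weight occurs in $V_{\omega_i+\omega_j}$. So it lies in the Cartan component, where the double braiding is $b(\omega_i,\omega_j)$. Proposition \ref{tri} gives the value $b(\omega_i-\alpha_i,\omega_j)$. The same argument for $c$ and $u'\ot u'$ gives $Q(\omega_i)=Q(\omega_i-\alpha_i)=Q(\omega_i)Q(\alpha_i)/t_i$.

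(ii) The plane in (\ref{two}) meets the Cartan component, so $s$ is an eigenvalue of (\ref{two}). If $z_i=0$, the square of (\ref{two}) is the scalar $s^2/t_i$, and therefore $t_i=1$.

Next consider the weight space of weight $n\omega_i-\alpha_i$ in $\Omega(X_{\omega_i})^{\ot n}$. It has a basis $e_1,\dots,e_n$, where $e_j$ has $u'$ in position $j$ and $u$ elsewhere. The inclusion of the summand $X_{n\omega_i}$ and the projection to it give a vector $w=\sum w_je_j$ and a functional $\varphi$ with $\varphi(w)\neq0$. The braiding of any two adjacent factors multiplies both $w$ and $\varphi$ by $s$. By (\ref{two}) this forces $w_{j+1}=yw_j$ and $\varphi(e_{j+1})=x\varphi(e_j)$. Hence
\[
0\neq\varphi(w)=w_1\varphi(e_1)(1+t_i+\dots+t_i^{\,n-1})
\]
for every $n$.
\end{proof}

\begin{lemma}\label{descend}
Let $\chi$ be any bicharacter of $P$ satisfying (\ref{Winv}). Then there is $t\in\C^\times$ with $Q(\alpha_i)=t^{d_i}$ for all $i$. If $q^2=t$, then $Q(\lambda)q^{-(\lambda,\lambda)}$ is a quadratic form on $P/\Lambda$.
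\end{lemma}

\begin{proof}
We have $b(\alpha_i,\lambda)=Q(\alpha_i)^{\lambda_i}$. For adjacent nodes with $d_i\le d_j$, the symmetry of $b(\alpha_i,\alpha_j)$ gives $Q(\alpha_j)=Q(\alpha_i)^{d_j/d_i}$. This proves the first statement. It follows that $Q(\lambda+\alpha_i)/Q(\lambda)=t^{d_i(\lambda_i+1)}$, and $q^{(\lambda,\lambda)}$ satisfies the same identity.
\end{proof}

\subsection{Uniqueness of the braided structure}

\begin{theorem}\label{main1}
Every category of type $\g$ is equivalent to a twist of $\cR_\zeta$, where $\zeta=1$ or $\zeta$ is not a root of unity. Two categories of type $\g$ are equivalent if and only if they have the same quadratic form $Q$.
\end{theorem}

\begin{proof}
Take $t$ from Lemma \ref{descend}. Choose $\zeta$ with $q^2=t$, and $\zeta=1$ if $t=1$. By Lemma \ref{matrices}, $\zeta$ is $1$ or is not a root of unity. After a twist and a rescaling of the Cartan products, we may assume that $\chi(\lambda,\mu)=q^{(\lambda,\mu)}$. We shall show that $\cC$ is then equivalent to $\cR_\zeta$. Since $\zeta$ and the twist were chosen using only $Q$, this proves both statements.

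Let $\mathcal A=\prod_\lambda\End\Omega(X_\lambda)$ be the algebra of natural endomorphisms of $\Omega$, not necessarily of degree zero. For $e\in\mathcal A$, denote its action on $\Omega(X)\ot\Omega(Y)$ by $\Delta(e)$. Let $R$ be $c$ followed by the flip, and let $\hat\chi$ act by $\chi(\mu,\mu')$ in bidegree $(\mu,\mu')$. By Proposition \ref{tri},
\[
R=\Theta\hat\chi,\qquad\Theta=1+\sum_{\beta>0}\Theta_\beta,
\]
where $\Theta_\beta$ is natural in both objects and has bidegree $(-\beta,\beta)$. For a linear functional $\psi$ on some $\End\Omega(Z)$, we call $(1\ot\psi)\Theta_\beta\in\mathcal A$ a \emph{left leg} and $(\psi\ot1)\Theta_\beta\in\mathcal A$ a \emph{right leg} of $\Theta_\beta$.

\medskip
\emph{Claim 1) Suppose that $\Theta_\gamma=0$ for $0<\gamma<\beta$. Then the left legs $f$ and right legs $e$ of $\Theta_\beta$ satisfy}
\[
\Delta(f)=f\ot1+K_\beta\ot f,\qquad\Delta(e)=e\ot K_\beta^{-1}+1\ot e .
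\]

The hexagon axioms say that $(\Delta\ot1)R=R_{13}R_{23}$ and $(1\ot\Delta)R=R_{13}R_{12}$. Move the factors $\hat\chi$ to the right and compare degrees. By the hypothesis only two terms remain in each identity:
\[
(\Delta\ot1)\Theta_\beta=(\Theta_\beta)_{13}+K_\beta\ot\Theta_\beta,\qquad
(1\ot\Delta)\Theta_\beta=(\Theta_\beta)_{13}+\Theta_\beta\ot K_\beta^{-1}.
\]
Applying $\psi$ proves the claim.

\medskip
\emph{Claim 2) If $t\ne1$, then $\cC$ is equivalent to $\cR_\zeta$.}

Since $z_i\ne0$, the operator $\Theta_{\alpha_i}$ has a nonzero right leg $E_i$. Claim 1 applies to it. As $E_i$ is natural, $R\Delta(E_i)=\Delta^{\rm op}(E_i)R$, that is,
\[
\Theta\,(E_i\ot1+K_i\ot E_i)=(E_i\ot1+K_i^{-1}\ot E_i)\,\Theta .
\]
The part of degree $\alpha_j$ in the second factor is
\[
[E_i\ot1,\Theta_{\alpha_j}]=\delta_{ij}(K_i-K_i^{-1})\ot E_i .
\]
Choose $\psi_j$ with $\psi_j(E_j)=(q_j-q_j^{-1})^{-1}$ and put $F_j=(1\ot\psi_j)\Theta_{\alpha_j}$. Then (\ref{EF}) holds, and Claim 1 gives (\ref{cop}). So $\Omega$ lifts to a monoidal functor $\cC\to\cR_\zeta$.

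By Propositions \ref{fiber} and \ref{qg}(i), this functor sends $X_\lambda$ to the simple module of highest weight $\lambda$. Hence it is a monoidal equivalence. By Propositions \ref{tri} and \ref{qg}(ii), the two braidings agree on a generator of $\Omega(X_\lambda)\ot\Omega(X_\mu)$, so they are equal.

\medskip
For the rest of the proof let $t=1$. Then $\chi=1$ and $K_\beta=1$. Call $e\in\mathcal A$ \emph{primitive} if $\Delta(e)=e\ot1+1\ot e$.

\medskip
\emph{Claim 3) Let $e,f\in\mathcal A$ be primitive of degrees $\beta,-\beta$, where $\beta>0$. If $fv_\rho=0$, then $f=0$. If $v_{2\rho}^*e=0$, then $e=0$.}

The embedding $\iota_{\lambda,\mu}$ shows that $fv_{\lambda+\mu}=0$ if and only if $fv_\lambda=0$ and $fv_\mu=0$. So $fv_\rho=0$ implies $fv_\lambda=0$ for all $\lambda$. Also $v_\lambda^*f=0$ by degrees. Now (\ref{expect}) gives
\[
f[g]=(1\ot v_\eta^*)\Delta(f)\Omega(g)v_\kappa=(1\ot v_\eta^*)\Omega(g)fv_\kappa=0
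\]
for all $g$, so $f=0$. Dually, the projections $m_{\lambda,\mu}$ show that $v_{2\rho}^*e=0$ implies $v_\lambda^*e=0$ for all $\lambda$. Also $ev_\lambda=0$ by degrees, and the same computation gives $e=0$.

\medskip
\emph{Claim 4) $\Theta=1$.}

Otherwise take $\beta>0$ of minimal height with $\Theta_\beta\ne0$. Its legs are primitive by Claim 1. Put $v=v_\rho$, and let $w$ be any vector of weight $2\rho-\beta$ in the Cartan component of $\Omega(X_\rho)\ot\Omega(X_\rho)$. Write
\[
w=w'\ot v+v\ot w''+(\text{terms in which neither factor has weight }\rho).
\]
By minimality, $Rw=w+\Theta_\beta(v\ot w'')=w+fv\ot v$. Here $f$ is the left leg defined by the functional $T\mapsto v_\rho^*(Tw'')$ on $\End\Omega(X_\rho)$.

We have $cw=w$ by (\ref{chi}). Comparing components gives $w'=w''$ and $w'+fv=w''$. So $f=0$ by Claim 3. This means that $v_\rho^*(ew'')=0$ for every right leg $e$, and then
\[
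(v_\rho^*\ot v_\rho^*)\Delta(e)w=2v_\rho^*(ew'')=0 .
\]
As $w$ was arbitrary, $v_{2\rho}^*e=0$. By Claim 3 all right legs vanish, a contradiction.

\medskip
Thus $\cC$ is symmetric and $\Omega$ is a symmetric fiber functor. A semisimple braided category is rigid if its fusion ring has a duality and the lengths of tensor powers grow at most exponentially \cite[Corollary 1.3]{EP}. So $\cC$ is rigid, and it is the representation category of an affine group scheme $H$ \cite{DM}. The group $H$ is algebraic and reductive because $\cC$ is finitely generated and semisimple. It is connected because each $X_\lambda\ne\mathbf 1$ generates infinitely many simple objects. Every isomorphism between the Grothendieck semirings of two connected complex reductive groups is induced by an isomorphism of the groups \cite{KLV}. Hence $\cC$ is equivalent to $\cR_1$.
\end{proof}

\section{Classification at large level}

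At level $k$ the limit which defines $\Omega$ is not available. We first let $k$ tend to infinity and apply Theorem \ref{main1}, which identifies the morphisms between tensor products of bounded length. Then we show that these morphisms determine all the others.

\subsection{Limit categories}

A \emph{word} is a tensor product of the objects $X_{\omega_i}$, which we call \emph{letters}. A category of type $\g$ or $\hat\g_k$ is recovered from its category of words by adding direct sums and summands. An equivalence may be taken to be strict and equal to the identity on words. It then preserves the Cartan products of Section 2.3.

Suppose that ribbon categories $\cC_k$ of type $\hat\g_k$ are given for infinitely many $k$. Fix a nonprincipal ultrafilter on this set of levels. A statement holds \emph{for almost all $k$} if it holds on a member of the ultrafilter. The ultrapower of $\C$ is algebraically closed of characteristic zero and has the cardinality of $\C$, so it is isomorphic to $\C$.

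Take the ultraproducts of the spaces $\Hom_{\cC_k}(w,w')$ for words $w,w'$ of finite length, and add sums and summands. Words of bounded length decompose as for $\g$ once $k$ is large. So we obtain a ribbon category $\cC_\infty$ of type $\g$ over the ultrapower, to which Section 3 applies.

Two ribbon structures $\theta,\theta'$ on a category of type $\g$ differ by a character $P/\Lambda\to\{\pm1\}$. Indeed, the ratio $\theta'_\lambda/\theta_\lambda$ is multiplicative on the constituents of tensor products and is invariant under duality. It is trivial on $\alpha_i$ because $X_{2\omega_i-\alpha_i}\subset X_{\omega_i}^{\ot2}$. Conversely, such a character can be used to change the ribbon structure of each $\cC_k$.

\begin{lemma}\label{param}
For all sufficiently large $k$, every ribbon category of type $\hat\g_k$ has the same form $Q$ as a twist of a Galois conjugate of $\cD_k$.
\end{lemma}

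\begin{proof}
Suppose that there are counterexamples $\cC_k$ for infinitely many $k$. All statements below hold for almost all $k$. The finitely many identities (\ref{Winv}) hold in $\cC_\infty$, hence in $\cC_k$. Take $t=t(k)$ from Lemma \ref{descend}, and put $n=k+h^\vee$. By that lemma it suffices to show that the order $\ell\le\infty$ of $t$ equals $dn$.

Twist $\cC_k$ so that $Q(\lambda)=q^{(\lambda,\lambda)}$, with $\zeta=1$ if $t=1$. By Theorem \ref{main1}, $\cC_\infty$ is equivalent to $\cR_\zeta$ for the limit parameter. After a change of the ribbon structure, the letters of $\cC_k$ have the dimensions of the fundamental modules at the parameter $q$. These modules generate the representation ring. So for every $\lambda\in P^+$, the image of $V_\lambda$ in the fusion ring of $\cC_k$ has dimension $\tr_{V_\lambda}K_{2\rho}$.

This number is zero in level $k+1$, so $t\ne1$. By Lemma \ref{matrices} applied to $\cC_\infty$, $\ell$ exceeds any fixed bound, and the dimension is given by (\ref{qdim}). Simple objects of a ribbon fusion category have nonzero dimension. Therefore:
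\begin{itemize}
\item[(a)] $\ell$ does not divide $(\lambda+\rho,\alpha)$ for any $\lambda\in P_k$ and $\alpha>0$;
\item[(b)] for each $\lambda\in P^+$ of level $k+1$, $\ell$ divides $(\lambda+\rho,\alpha)$ for some $\alpha>0$.
\end{itemize}

For each positive root $\alpha\ne\vartheta$, fix $\gamma_\alpha\in P$ of negative level with $(\gamma_\alpha,\alpha)=0$. The levels of the $\omega_i$ have greatest common divisor $1$. So there is $\lambda\in P^+$ of level $k+1$ such that all $\lambda+\gamma_\alpha$ are dominant. By (a), the root in (b) must be $\vartheta$. Thus $\ell$ divides $(\lambda+\rho,\vartheta)=dn$, and $\ell'=\ell/\gcd(\ell,d)$ divides $n$.

If $\ell'<n$, then $n-\ell'\ge n/2$, so some $\lambda\in P_k$ has $(\lambda+\rho,\vartheta)=d(n-\ell')$. This contradicts (a). Hence either $\ell=dn$, or $d>1$ and $\ell=n$.

In the last case let $\vartheta_s$ be the highest short root, and choose $\lambda\in P^+$ with $(\lambda+\rho,\vartheta_s)=n$. This is possible for large $n$, as the numbers $(\omega_i,\vartheta_s)$ have greatest common divisor $1$. Since $\vartheta_s^\vee$ is the highest coroot and differs from $\vartheta^\vee$, we get $\langle\lambda+\rho,\vartheta^\vee\rangle<n$. So $\lambda\in P_k$, contrary to (a).
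\end{proof}

\subsection{Paths}

Fix an integer $r_0$, independent of $k$, such that the divided powers $F_j^{(n)}$ with $n>r_0$ vanish on all fundamental modules. Let $Y=X_{\omega_i}$, and let $\nu,\nu'\in P_k$ be such that $\nu'-\nu$ is a weight of $V_{\omega_i}$. Define dominant weights $\xi,\eta,\eta'$ by
\begin{equation}\label{xi}
\xi_j=\max\{0,\min(\nu_j,\nu'_j)-r_0\},\qquad\eta=\nu-\xi,\qquad\eta'=\nu'-\xi .
\end{equation}
Then $\eta$ and $\eta'$ lie in a finite set independent of $k$. For $e:X_{\eta'}\to Y\ot X_\eta$ and $e':Y\ot X_\eta\to X_{\eta'}$ put
\begin{align*}
e*\xi&=(1\ot m_{\eta,\xi})(e\ot1)\iota_{\eta',\xi}:X_{\nu'}\to Y\ot X_\nu,\\
e'*\xi&=m_{\eta',\xi}(e'\ot1)(1\ot\iota_{\eta,\xi}):Y\ot X_\nu\to X_{\nu'} .
\end{align*}

\begin{lemma}\label{span}
In $\cD_k$, every morphism $X_{\nu'}\to Y\ot X_\nu$ has the form $e*\xi$, and every morphism $Y\ot X_\nu\to X_{\nu'}$ has the form $e'*\xi$.
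\end{lemma}

\begin{proof}
The dual of a letter is a letter, so the second statement follows from the first by adjunction. It suffices to prove the first one for tilting modules. There $X_{\nu'}$ is a Weyl module and $X_\nu$ is induced from the negative Borel subalgebra.

Use the tensor identity, Frobenius reciprocity and the presentation of Weyl modules \cite{APW,L}. They show that $f\mapsto(1\ot v_\nu^*)f(v_{\nu'})$ identifies $\Hom(X_{\nu'},Y\ot X_\nu)$ with
\[
\{x\in Y(\nu'-\nu):F_j^{(n)}x=0\text{ for all $j$ and all }n>\nu_j'\}.
\]
Here $v_{\nu'}$ and $v_\nu^*$ are the highest weight vector and functional. For each $j$, either $\eta'_j=\nu'_j$ or both numbers are at least $r_0$. So the pair $(\eta,\eta')$ gives the same subspace of $Y$. Under these identifications $e\mapsto e*\xi$ is multiplication by a nonzero scalar.
\end{proof}

Choose bases of the finitely many spaces $\Hom(X_{\eta'},Y\ot X_\eta)$ and $\Hom(Y\ot X_\eta,X_{\eta'})$. For basis elements $e,e'$, we call $e*\xi$ an \emph{edge} and $e'*\xi$ a \emph{coedge}. For a word $w=Y_n\ot\cdots\ot Y_1$, a \emph{path} is a composite of edges
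\[
X_{\nu^n}\to Y_n\ot X_{\nu^{n-1}}\to\cdots\to w\ot X_{\nu^0}.
\]
A \emph{copath} is a composite of coedges in the opposite direction. By Lemma \ref{span} and semisimplicity, paths span $\Hom(X_{\nu'},w\ot X_\nu)$ in $\cD_k$, and copaths span the dual space.

Let $S_{\lambda,\mu}$ be the trace of the double braiding on $X_\lambda\ot X_\mu$. Let $Z_i$ be the natural endomorphism which encircles an object with a loop labelled $X_{\omega_i}$. It acts on $X_\lambda$ by $S_{\omega_i,\lambda}/S_{0,\lambda}$. The category $\cD_k$ is modular and the letters generate its fusion ring, so these $r$ scalars determine $\lambda$. Interpolation gives the following fact:
\begin{itemize}
\item[($*$)] on an object of $\cD_k$ with at most $n$ different constituents, each isotypic projection is a polynomial in $Z_1,\dots,Z_r$ of degree less than $n$.
\end{itemize}
The polynomial depends only on the labels involved and on the $S$-matrix.

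\subsection{Classification}

\begin{theorem}\label{main2}
There is an integer $k_0(\g)$ such that the following hold for all $k\ge k_0(\g)$.

(i) Every ribbon category of type $\hat\g_k$ is equivalent, as a braided category, to a twist of a Galois conjugate of $\cD_k$.

(ii) Two such categories are equivalent if and only if they have the same quadratic form $Q$. The equivalence is then unique up to monoidal isomorphism.
\end{theorem}

\begin{proof}
By Lemma \ref{param} it suffices to prove two statements for large $k$. The first is that a ribbon category of type $\hat\g_k$ with the same $Q$ as $\cD_k$ is equivalent to $\cD_k$. The second is that every equivalence $\cD_k\to\cD_k$ is isomorphic to the identity.

Suppose that the first statement has counterexamples $\cC_k$ for infinitely many $k$. Theorem \ref{main1} gives an equivalence $\Psi:\cD_\infty\to\cC_\infty$. After changing the ribbon structures of the $\cC_k$ by a sign character, $\Psi$ is a ribbon functor.

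Choose $L\ge2$ at least as large as the lengths of all words $T_{\eta'}$ and $Y\ot T_\eta$ arising from (\ref{xi}). For words $w,w'$ of length at most $L$, choose a basis of $\Hom_{\cD_\infty}(w,w')$, containing the identity if $w=w'$. Call its elements \emph{symbols}. Choose the bases which define edges and coedges in $\cD_\infty$ as well. Fix representatives of these finitely many morphisms in $\cD_k$, and of their images under $\Psi$ in $\cC_k$. For almost all $k$, every symbol, path and copath now has a value in both categories. The braidings of letters are the same linear combinations of symbols on both sides.

\medskip
\emph{Claim 1) For almost all $k$, the categories $\cC_k$ and $\cD_k$ have the same dimensions and the same $S$-matrix.}

Because of $\Psi$, the dimensions and the scalars $\theta_\lambda$ agree on letters. The dimensions then agree on all objects, since the letters generate the fusion ring. The $\theta_\lambda$ agree on $P_k$, since $\theta_{\lambda+\mu}=b(\lambda,\mu)\theta_\lambda\theta_\mu$. The balancing equation expresses $S$ through these numbers and the fusion rules. In particular ($*$) holds in $\cC_k$ with the same polynomials.

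\medskip
\emph{Claim 2) For almost all $k$ the following holds. For every symbol $\phi:w\to w'$, every path $p:X_{\nu'}\to w\ot X_\nu$ and every copath $p':w'\ot X_\nu\to X_{\nu'}$, the scalar $p'(\phi\ot1)p$ is the same in $\cC_k$ and $\cD_k$.}

Otherwise choose a triple $(\phi,p,p')$ violating this for almost all $k$. We may assume that $w$ and $w'$ are not both empty. The triple involves at most $2L$ edges and coedges. Their weights $\xi$ from (\ref{xi}) differ from one another by bounded amounts. Let $\xi^0$ be their coordinatewise minimum.

Each edge can be written as $(e*(\xi-\xi^0))*\xi^0$, and so can each coedge. There are only finitely many possibilities for $\phi$ and for the list of the morphisms $e*(\xi-\xi^0)$. We may therefore assume that these data are fixed, and that only $\xi^0$ depends on $k$. The fixed data are morphisms of $\cD_\infty$ and $\cC_\infty$ which correspond under $\Psi$.

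The scalar in question, multiplied by $\dim X_{\nu'}\neq0$, is the trace of a composite of two kinds of morphisms. The first kind is a fixed morphism tensored with $1_{X_{\xi^0}}$. The second kind is an identity tensored with the projection $\iota_{\eta,\xi^0}m_{\eta,\xi^0}$ of $X_\eta\ot X_{\xi^0}$, where $\eta$ is fixed. By (\ref{bound}) and ($*$), this projection is a polynomial in the $Z_i$ of degree less than $\dim V_\eta$. Its coefficients depend on $k$, but they are the same in both categories. It is therefore enough to compare the finitely many traces obtained by replacing each projection with a monomial.

Each such trace is the invariant of a ribbon graph. The graph consists of a $0$-framed unknot labelled $X_{\xi^0}$ and a fixed graph in the complementary solid torus. Cut this solid torus along a meridian disc. The fixed graph becomes an endomorphism $\gamma$ of a fixed object $W$, and the invariant equals
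\[
\tr\bigl((\gamma\ot1)\,c_{X_{\xi^0},W}\,c_{W,X_{\xi^0}}\bigr)=\sum_\lambda\tr\bigl(\gamma|_{\Hom(X_\lambda,W)}\bigr)\,S_{\lambda,\xi^0}.
\]
As $\Psi$ is a ribbon functor, it preserves $\gamma$. So the finitely many traces on the right agree for almost all $k$. The $S$-matrices agree by Claim 1. This contradicts the choice of the triples.

\medskip
\emph{Claim 3) For almost all $k$, the symbols generate the category of words of $\cD_k$ under composition, tensor product and linear combination.}

The subcategory they generate contains the braidings, their inverses and the duality maps of letters. Hence it contains the $Z_i$ on every word. By ($*$) it contains the projections $T_\lambda\to X_\lambda$, and so all $m_{\lambda,\mu}$ and $\iota_{\lambda,\mu}$. By the choice of $L$ it contains all edges and coedges. Finally, $\Hom(w,w')$ is spanned by composites of a copath $w\ot X_0\to X_{\nu'}$ and a path $X_{\nu'}\to w'\ot X_0$.

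\medskip
Fix $k$ for which the three claims hold. Apply Claim 2 to the identity of a letter $Y$. The pairing between edges and coedges has the same matrix in both categories. By Lemma \ref{span}, its rank is the multiplicity of $X_{\nu'}$ in $Y\ot X_\nu$, which is common to both. So we can select edges which form a basis of $\Hom(X_{\nu'},Y\ot X_\nu)$ in both categories, and the dual bases are the same combinations of coedges.

The paths made of selected edges form bases of the spaces $\Hom(X_{\nu'},w\ot X_0)$ for all words $w$. A morphism $w\to w'$ is the same as a family of matrices in these bases, one for each $\nu'$. Matching the matrices gives a linear isomorphism $\Psi_k$ from the category of words of $\cD_k$ to that of $\cC_k$, which preserves the labels.

A morphism $1\ot\phi\ot1$, with $\phi$ a symbol, changes only the corresponding segment of a path. Its matrix entries are combinations of the scalars in Claim 2, with the same coefficients on both sides. Thus $\Psi_k$ sends its value in $\cD_k$ to its value in $\cC_k$. By Claim 3, $\Psi_k$ is monoidal. It preserves the braidings of letters, so it is braided. This contradicts the choice of $\cC_k$ and proves the first statement.

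For the second statement, suppose that there are equivalences $G_k:\cD_k\to\cD_k$ not isomorphic to the identity for infinitely many $k$. The limit parameter of the $\cD_k$ is not a root of unity. By Theorem \ref{main1} and Proposition \ref{qg}(iii), the limit of the $G_k$ is isomorphic to the identity. This isomorphism is given by one scalar for each letter. After conjugating $G_k$ by representatives of these scalars, $G_k$ fixes all symbols for almost all $k$. By Claim 3 it is then the identity, a contradiction.
\end{proof}

\section{Extensions of vertex operator algebras}

We now return to the setting of \cite{DJY}, where the braiding matrices of one tensor factor had to be computed. For fusion rules of type $\hat\g_k$ with $k$ large, no such computation is needed.

Let $U^1,U^2$ be simple, self-dual, rational and $C_2$-cofinite vertex operator algebras of CFT type. Assume that every irreducible $U^a$-module other than $U^a$ has positive conformal weight. Then the module categories are modular \cite{H}, and all their categorical dimensions are positive \cite{DLN}.

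\begin{theorem}\label{main3}
Let $k\ge k_0(\g)$. For $a=1,2$, let $W^a_\lambda$, $\lambda\in P_k$, be inequivalent irreducible $U^a$-modules with conformal weights $h^a_\lambda$. Assume that $W_0^a=U^a$ and that their fusion products are given by the level $k$ fusion rules. Then
\[
\mathcal U=\bigoplus_{\lambda\in P_k}W^1_\lambda\ot W^2_\lambda
\]
has a simple vertex operator algebra structure extending its $U^1\ot U^2$-module structure if and only if $h^1_\lambda+h^2_\lambda\in\mathbb Z$ for all $\lambda$. This structure is unique up to isomorphism.
\end{theorem}

\begin{proof}
The condition is clearly necessary, so assume it. Let $\cC$ be the category spanned by the $X_\lambda=W^1_\lambda$. Let $\cC'$ be the category spanned by the contragredient modules $X_\lambda=(W^2_\lambda)'$, with the reversed braiding. Both are ribbon categories of type $\hat\g_k$, and they have the same scalars $\theta_\lambda$.

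Simple extensions of $U^1\ot U^2$ correspond to connected \'etale algebras with $\theta=1$ in its module category \cite{HKL,KO}. By \cite[Theorem 3.6]{DNO}, each equivalence $\cC\to\cC'$ defines a connected \'etale algebra structure on $\mathcal U$, and every such structure arises in this way. Isomorphic equivalences give isomorphic algebras. By Theorem \ref{main2}(ii), it remains to prove that $Q_\cC=Q_{\cC'}$.

The identity $b(\lambda,\mu)=\theta_{\lambda+\mu}/(\theta_\lambda\theta_\mu)$ shows that the two categories have the same $b$. So $\epsilon=Q_{\cC'}/Q_\cC$ is a character of $P$ with values $\pm1$. Both forms satisfy (\ref{Winv}) by Theorem \ref{main2}(i), hence $\epsilon$ is trivial on $\Lambda$. By Theorem \ref{main2}(ii), $\cC'$ is equivalent to $\cC^\epsilon$. The ribbon structure with positive dimensions is unique, so the equivalence preserves it. On $\cC^\epsilon$ this structure is $\epsilon(\lambda)\theta_\lambda$, and on $\cC'$ it is $\theta_\lambda$. Therefore $\epsilon=1$.
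\end{proof}

\end{document}
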